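\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\cnt}{\mathrm{cnt}}
\newcommand{\quo}{\mathrm{quota}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\one}{\mathbf{1}}

\title{Online DNF Learning via Causal Features}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give two algorithms for online learning over $\zo^n$, where an adversary chooses the examples one at a time.
\begin{itemize}
\item[(1)] The first is a deterministic learner for arbitrary $s$-term DNF formulas. It makes no membership queries, and both its number of mistakes and its time per trial are at most $\exp(n^{3/10}\log^{O(1)}(ns))$. This improves the exponent $1/3$ of Klivans and Servedio, which is optimal for learners that represent DNFs as halfspaces over a fixed set of features.
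\item[(2)] The second learns conjunctions under arbitrary labels. It achieves average regret $\eps$ in time $\exp(n^{3/10}\log^{O(1)}(n/\eps))$ per trial. Polynomial approximation gives the exponent $1/2$ for this problem.
\end{itemize}
Both rest on an approximation theorem for \emph{causal features}, whose value on an example may depend on the examples that came before it. We construct one family of such features whose span approximates every conjunction on every sequence of examples.
\end{abstract}

\section{Introduction}

\subsection{Background}

How quickly an unknown DNF formula can be learned has been a central question of learning theory since Valiant raised it \cite{Val84}. We study it in the \emph{mistake-bound model} \cite{Lit88}. In each trial an adversary presents $a\in\zo^n$, the learner predicts $f(a)$, and the true value is then revealed. A learner in this model yields an exact learner from equivalence queries and a distribution-free PAC learner \cite{Ang88,Lit88}. Efficient PAC learning does not in general yield efficient mistake-bound learning if one-way functions exist \cite{Blu94}.

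\medskip\noindent\textbf{General DNF formulas.}
Bshouty \cite{Bsh96} learned polynomial-size DNFs from equivalence queries in time $2^{\tilde O(\sqrt n)}$. Klivans and Servedio \cite{KS04} reduced this to $2^{\tilde O(n^{1/3})}$ by writing every such DNF as a halfspace over low-degree monomials. Razborov and Sherstov \cite{RS10} then proved that polynomial-size DNFs have sign-rank $2^{\Omega(n^{1/3})}$, so no other fixed choice of features does substantially better. The known lower bounds for general algorithms are only quasipolynomial; see \cite{Var26}.

\medskip\noindent\textbf{Membership queries.}
Alman, Nadimpalli, Patel and Servedio \cite{ANPS25a} used random walks and membership queries to list-decode one term of any DNF, and to PAC learn DNFs whose terms all have the same length, in quasipolynomial time. They later gave a $\mathrm{poly}(n)\,2^{\tilde O(\sqrt s)}$-time exact learner for $s$-term DNFs that uses queries \cite{ANPS25b}. Neither result improves on \cite{KS04} for general polynomial-size DNFs. Under cryptographic assumptions, membership queries do not help with that class \cite{AK95}, so it is natural to look for progress without them.

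\medskip\noindent\textbf{Features that depend on the distribution.}
Polynomial regression agnostically learns conjunctions in time $2^{\tilde O(\sqrt n)}$ \cite{KKMS08}, and the same approximation works online. Diakonikolas, Kane and Ren \cite{DKR25} and Chen, Patel and Servedio \cite{CPS26} improved the PAC bound to $2^{\tilde O(n^{1/3})}$ by adapting to the example distribution. Patel \cite{Pat26} used these algorithms to learn a subclass of read-once DNFs faster than its sign-rank allows. These works are the closest to ours. They assume a fixed example distribution, and for general DNFs they leave the exponent at $1/3$. In a related vein, Bottesch, Gavinsky and Klauck \cite{BGK15} give quantum protocols of cost $\tilde O(n^{1/4})$ for set disjointness when both inputs come from a known product distribution.

\subsection{Our Results}

Our main result lowers the exponent for general DNFs, with no assumption on the examples.

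\begin{theorem}[Online learning of DNF]\label{thm:dnf}
There is a deterministic algorithm that, given $n$ and $s$, learns every $s$-term DNF over $\zo^n$ in the mistake-bound model. Its number of mistakes and its time per trial are at most
\[
\exp\bigl(n^{3/10}\log^{O(1)}(ns)\bigr).
\]
\end{theorem}

The same bound follows for exact learning from equivalence queries alone and, up to a factor polynomial in the inverse error, for distribution-free PAC learning. Our second result allows arbitrary labels. In it, the learner outputs in trial $t$ the probability $q_t$ with which it predicts $1$.

\begin{theorem}[Agnostic online learning of conjunctions]\label{thm:agn}
There is an algorithm that, given $n$ and $\eps$, runs in time $K=\exp(n^{3/10}\log^{O(1)}(n/\eps))$ per trial and has the following guarantee. For every sequence $(a_1,b_1),\dots,(a_R,b_R)\in\zo^n\times\zo$ and every conjunction $T$,
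\[
\sum_{t=1}^R|q_t-b_t|\;\le\;\sum_{t=1}^R|T(a_t)-b_t|+\eps R+K .
\]
\end{theorem}

Both theorems follow from one approximation result. A \emph{causal feature} $\phi$ is a rule that assigns to a sequence $a_1,\dots,a_M$ numbers $\phi_1,\dots,\phi_M\in[0,1]$, where $\phi_t$ depends only on $a_1,\dots,a_t$.

\begin{theorem}[Causal approximation]\label{thm:approx}
Let $n\ge2$ and let $1/\eps\ge2$ be an integer. There are explicit integers $M,A$ and an explicit family $\Phi$ of causal features such that:
\begin{itemize}
\item[(i)] $A^2|\Phi|/\eps^2\le M\le\exp\bigl(n^{3/10}\log^{O(1)}(n/\eps)\bigr)$;
\item[(ii)] the values $(\phi_t)_{\phi\in\Phi}$ can be computed from $a_1,\dots,a_t$ in time $\mathrm{poly}(M)$;
\item[(iii)] for every $a_1,\dots,a_M\in\zo^n$ and every conjunction $T$, there is $c\in\mathbb R^\Phi$ with $\|c\|_1\le A$ and
\[
\sum_{t=1}^M\Bigl|T(a_t)-\sum_{\phi\in\Phi}c_\phi\phi_t\Bigr|\le\eps M .
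\]
\end{itemize}
\end{theorem}

\begin{remark}[What remains open]
We do not reach quasipolynomial time for general DNFs, which is the goal toward which \cite{ANPS25a} is directed. Our hypotheses are also not DNFs. The progress is that $n^{1/3}$ is not the right exponent, even against an adaptive adversary.
\end{remark}

\subsection{Technical Overview}

Identify an example with the set $x$ of literals it falsifies, and a conjunction with its set $y$ of literals. We want to approximate the indicator of $Z=0$, where $Z=|x\cap y|$. In this overview we ignore logarithmic factors and write $g=n^{1/10}$.

\subsubsection{Approximating on a Stable Piece}

We cut the sequence into $\exp(g^3)$ pieces. On each piece that matters, no cheap test distinguishes the examples with $Z=0$ from the piece as a whole. This has two consequences. First, after deleting frequent coordinates, none of which lies in $y$, each example has only $\sigma=n/g^3=g^7$ elements. Second, the mean of $Z$ is at most $\sigma/g^3=g^4$.

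If $Z$ never exceeded $g^4$, a Chebyshev polynomial $P(Z)$ of degree $g^2$ would suffice. But $P$ is enormous on the rare examples with large $Z$. We suppress those by multiplying $P(Z)$ by the indicator that $x$ avoids $Y$, where $Y$ is a random $g^{-2}$ fraction of $y$. It remains to approximate that indicator to error $\exp(-g^2)$.

The set $x\cap Y$ has mean size $g^2$. If its elements were independent, inclusion--exclusion truncated at depth $g^2$ would be accurate enough. To handle dependence, call $j$ a \emph{neighbor} of a set $J$ if $j$ is unusually frequent among the examples containing $J$. We run inclusion--exclusion over non-neighbors only, so that the expansion converges, and treat the neighbors with a second polynomial. An entropy argument shows that the neighbors of any relevant $J$ make up a $g^2/g^3$ fraction of $x$. That leaves $g^6$ elements, of which $g^4$ lie in $Y$. The second polynomial therefore has degree $\sqrt{g^4\cdot g^2}=g^3$.

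\subsubsection{Finding the Pieces Online}

The neighbor sets depend on the data, which is why the sign-rank bound does not apply. An online learner must commit to them before it has seen most of the sequence. We use two devices for this.

First, splitting a piece into an early and a late part is itself one of the cheap tests. On a stable piece, frequencies measured in the early part therefore remain useful in the late part. Second, each small set $J$ receives a quota, and $j$ becomes a neighbor of $J$ when $J\cup\{j\}$ exhausts its quota. The quotas bound the tail of the inclusion--exclusion expansion on every sequence. A ladder of intermediate thresholds keeps the neighbor sets small.

\medskip\noindent\textbf{Sources of ideas.}
Deleting frequent coordinates adapts the statistical query algorithm of \cite{DKR25}; a similar reduction appears in \cite{BFS86}. Our entropy potential is in the style of correlation rounding \cite{RT12}. Using one stretch of an arbitrary sequence to predict the next comes from selective prediction \cite{Dru13,QV19}. The small-error polynomials go back to \cite{KLS96,BCWZ99}.

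\part{Causal Approximation of Conjunctions}

\section{Preliminaries}

\subsection{Notation and Parameters}

Put $L=\lceil100\ln(n/\eps)\rceil$ and $g=\lceil n^{1/10}\rceil$. If $g<L^{20}$, then $n<g^3L^{140}$, and Theorem~\ref{thm:approx} holds with $\Phi$ the family of all $3^n$ satisfiable conjunctions, $A=1$ and $M=3^n/\eps^2$. So we assume $g\ge L^{20}$. This implies $L\ge10^4$ and $g^{10}/2\le n\le g^{10}$. Set
\[
B=g^3,\quad \sigma=g^7L^2,\quad r=g^2L^8,\quad \Delta=g^6L^{12},\quad d=2g^3L^{14},\quad M=2^{10dL}.
\]
Let $\Theta=\{1,2,4,\dots,2M\}$. Then $|\Theta|\le n$, $\sigma\le n$, $r\le B$ and $\ln(3n)\le L/50$.

Index the literals by $[2n]$, and let $x_t\subseteq[2n]$ be the set of literals falsified by $a_t$. Throughout Part~I we fix a conjunction $T$ with literal set $y$, and put
\[
D=\{t\in[M]: x_t\cap y=\emptyset\}=\{t:T(a_t)=1\}.
\]
The conjunction is used only in the analysis, and no feature depends on it.

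A \emph{weighting} is a vector $w\in[0,1]^M$. We write $|w|=\sum_tw_t$ and call $|w|_D=\sum_{t\in D}w_t$ its \emph{$D$-weight}. For sets $x$ and $S$, let $\Av_S(x)=\one[x\cap S=\emptyset]$. We abbreviate $J\cup\{j\}$ to $J+j$. Entropies are in nats.

\subsection{Divergence}

\begin{fact}\label{fact:kl}
If $\KL(P\|Q)\le\eta$, then every event $E$ satisfies $P(E)\le2Q(E)+2\eta$ and $Q(E)\le2P(E)+2\eta$.
\end{fact}

\begin{proof}
By Jensen's inequality, $\KL(P\|Q)\ge-2\ln\sum_i\sqrt{P_iQ_i}\ge\sum_i(\sqrt{P_i}-\sqrt{Q_i})^2$. The last sum is at least $(\sqrt{P(E)}-\sqrt{Q(E)})^2$.
\end{proof}

We also apply Fact~\ref{fact:kl} to mutual information, which is the divergence of a joint law from the product of its marginals.

\subsection{Polynomials}

\begin{lemma}\label{lem:cheb}
Let $1\le k\le R\le n$ be integers and let $d'\ge L\sqrt{Rk}$. There is a polynomial $P$ of degree at most $d'$ such that $P(0)=1$ and, for integers $z$,
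\[
|P(z)|\le e^{-k}\quad(1\le z\le R),\qquad |P(z)|\le e^{-k}(2z/R)^{d'}\quad(z>R).
\]
\end{lemma}

\begin{proof}
Let $b=\lceil2\sqrt{Rk}(\ln R+2)\rceil$, let $C_b$ be the Chebyshev polynomial of degree $b$, and set
\[
P(z)=\prod_{i=1}^k\Bigl(1-\frac zi\Bigr)\cdot\frac{C_b(1+(k-z)/R)}{C_b(1+k/R)} .
\]
Its degree is $b+k\le\sqrt{Rk}(2\ln R+6)\le d'$. For $0\le v\le1$ we have $C_b(1+v)\ge\frac12(1+\sqrt v)^b\ge\frac12e^{b\sqrt v/2}$, so the denominator is at least $R^ke^k$. The product vanishes at $1,\dots,k$, and has absolute value $\binom{z-1}{k}\le z^k$ for $z>k$. The numerator has absolute value at most $1$ for $k<z\le R$, and at most $(2z/R)^b$ for $z>R$.
\end{proof}

\section{Splitting a Stream}

A \emph{stream} is a sequence $z_1,\dots,z_M$ of nonempty subsets of a universe of size at most $3n$.

\begin{definition}[Splitters, menus and nodes]
A \emph{splitter} is a rule that writes a weighting $w$ as a sum of weightings $w^1,\dots,w^q$, called its \emph{parts}, where $w^i_t$ depends only on $(z_1,w_1),\dots,(z_t,w_t)$.

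A \emph{menu} is a finite set of splitters, each with an integer \emph{price} in $[1,BL]$. For each $\kappa$, the splitters of price $\kappa$ must have at most $e^\kappa$ parts in total.

A menu and a root weighting define a tree of \emph{nodes}, in which the children of $w$ are all parts of all splitters applied to $w$. The \emph{cost} of a node is the sum of the prices on its path from the root.
\end{definition}

Summing $e^{-2\kappa}$ over the children of a node, where $\kappa$ is the price of the child, gives at most $\sum_{\kappa\ge1}e^{-\kappa}<0.6$. Hence $\sum_we^{-2\,\mathrm{cost}(w)}\le3$, and
\begin{equation}\label{eq:count}
\text{there are at most $3e^{2C}$ nodes of cost at most $C$.}
\end{equation}

Given a node $w$ with $|w|_D>0$ and a splitter, consider the following experiment. Draw a time $t$ with probability proportional to $w_t$. Draw a part $\mathbf i$ with probability $w^{\mathbf i}_t/w_t$. Independently of $\mathbf i$, draw a uniform element $\bj\in z_t$. We write $\Pr$ for probabilities in this experiment and $\Pr_D$ for probabilities conditioned on $t\in D$. Let $\pi'$ and $\pi$ be the laws of $\mathbf i$ under $\Pr$ and $\Pr_D$. The \emph{gain} of the splitter at $w$ is
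\[
\KL(\pi\|\pi')+I_D(\mathbf i;\bj),
\]
where $I_D$ denotes mutual information under $\Pr_D$.

\begin{definition}[Negligible and stable nodes]
A node $w$ is \emph{negligible} if $|w|_D<e^{-L}|w|$ or $|w|<e^{BL}$. It is \emph{stable} if it is not negligible and every splitter in the menu has gain at most $\kappa/B$ at $w$, where $\kappa$ is the price of that splitter.
\end{definition}

The next lemma says that if a constant fraction of each stable node can be handled, then almost all of $D$ can be handled.

\begin{lemma}[Decomposition]\label{lem:decomp}
Fix a stream, a menu and a root $w^0$. Suppose that for each stable node $w$ we select a splitter and mark some of its parts, of total $D$-weight at least $|w|_D/4$. Then there is a collection $\mathcal S$ of stable nodes, with collection of marked parts $\mathcal G$, such that:
\begin{itemize}
\item[(a)] every node in $\mathcal S\cup\mathcal G$ has cost at most $BL^3$;
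\item[(b)] $\sum_{v\in\mathcal G}v\le w^0$ coordinatewise, and $\bigl|w^0-\sum_{v\in\mathcal G}v\bigr|_D\le2e^{-L}|w^0|+e^{3BL^3}$;
\item[(c)] $\sum_{w\in\mathcal S}|w|\le8L|w^0|$.
\end{itemize}
\end{lemma}

\begin{proof}
We maintain $w^0$ as a sum of active, discarded and marked nodes. Initially only $w^0$ is active. There are $8L$ rounds.

In a round, we grow a tree from each active node $u$. A leaf is expanded if it is neither stable nor negligible and its cost exceeds that of $u$ by less than $4BL$. It is expanded using a splitter whose gain exceeds $\kappa/B$. When no leaf can be expanded, we discard the negligible leaves. We put each stable leaf in $\mathcal S$, apply its selected splitter, and put the marked parts in $\mathcal G$. The unmarked parts and the remaining leaves are the active nodes of the next round.

A round adds at most $6BL$ to any cost, which gives (a). The stable leaves of one round sum to at most $w^0$, which gives (c).

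For (b), let $H(w)$ be the entropy of $\bj$ under $\Pr_D$ at $w$, and define
\[
\Psi(w)=\ln\frac{|w|_D}{|w|}-H(w)\le0 .
\]
For any splitter,
\[
\sum_i\pi_i\Psi(w^i)-\Psi(w)=\sum_i\pi_i\ln\frac{\pi_i}{\pi'_i}+I_D(\mathbf i;\bj),
\]
which is its gain. Suppose $u$ is active and not negligible, so that $\Psi(u)\ge-2L$. Walk down its tree, choosing each part with probability $\pi_i$. This reaches each leaf with probability proportional to its $D$-weight. A step of price $\kappa$ raises $\Psi$ by more than $\kappa/B$ in expectation, so the expected total price of the walk is at most $2BL$. By Markov's inequality, the leaves that are neither stable nor negligible carry at most half of $|u|_D$.

Each round therefore multiplies the active $D$-weight by at most $\frac12+\frac12\cdot\frac34=\frac78$. After $8L$ rounds it is at most $e^{-L}|w^0|$. The discarded nodes with $|w|_D<e^{-L}|w|$ have total $D$-weight at most $e^{-L}|w^0|$. By \eqref{eq:count}, the other discarded nodes have total weight at most $3e^{2BL^3}e^{BL}\le e^{3BL^3}$.
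\end{proof}

\section{Reduction to Sparse Examples}\label{sec:sparse}

We first work with the stream $x_1,\dots,x_M$. For a weighting $w$ and $\theta\in\Theta$, define the \emph{trimmed} sets
\[
x_t^{w,\theta}=\Bigl\{j\in x_t:\ \sum_{t'\le t}w_{t'}\one[j\in x_{t'}]\le\theta\Bigr\}.
\]
The \emph{first menu} consists of the following two-part splitters, all of price $L$:
\begin{itemize}
\item for each $j\in[2n]$ and $\theta\in\Theta$, split according to whether $j\in x_t^{w,\theta}$;
\item for each $\theta\in\Theta$, split according to whether $|x_t^{w,\theta}|\le\sigma$.
\end{itemize}
There are at most $2(2n+1)n\le e^L$ parts in total.

\begin{lemma}\label{lem:trim}
If $w$ is stable for the first menu, then there is $\theta\in\Theta$ such that $x_t^{w,\theta}\cap y=x_t\cap y$ for all $t$, and $\Pr_D[|x_t^{w,\theta}|\le\sigma]\ge1/2$.
\end{lemma}

\begin{proof}
Let $\eta=L/B$. Nothing is trimmed at threshold $2M$, so the menu contains the test $j\in x_t$. For $j\in y$ this event has probability $0$ under $\Pr_D$. By Fact~\ref{fact:kl}, $\Pr[j\in x_t]\le2\eta$.

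Since $1\le2\eta|w|\le M$, we can choose $\theta\in\Theta$ with $2\eta|w|\le\theta\le4\eta|w|$. Then no element of $y$ is ever trimmed. For every $j$, the definition of trimming gives $\Pr[j\in x_t^{w,\theta}]\le\theta/|w|\le4\eta$. By Fact~\ref{fact:kl}, $\Pr_D[j\in x_t^{w,\theta}]\le10\eta$. The mean of $|x_t^{w,\theta}|$ under $\Pr_D$ is thus at most $20n\eta\le20g^7L\le\sigma/2$, and Markov's inequality completes the proof.
\end{proof}

Let $U$ consist of $[2n]$ and $\sigma$ dummy elements. Each pair $(w,\theta)$ defines a \emph{sparse instance}, as follows. Its root is $u_t=w_t\one[|x_t^{w,\theta}|\le\sigma]$. Its set $z_t\subseteq U$ is $x_t^{w,\theta}$ padded to size exactly $\sigma$ with an initial segment of the dummies. If $|x_t^{w,\theta}|>\sigma$, then $z_t$ is the set of all dummies. For the pairs supplied by Lemma~\ref{lem:trim},
\begin{equation}\label{eq:faithful}
z_t\cap y=x_t\cap y\qquad\text{whenever }u_t>0 .
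\end{equation}

\section{Screening a Sparse Stream}\label{sec:screen}

We now define a menu for sparse instances. The lemmas of this section and Lemma~\ref{lem:poly} concern an instance that satisfies \eqref{eq:faithful}.

\subsection{The Second Menu}

The splitters are indexed by pairs $(W,\tau)$, where $W\in\Theta$ and $\tau=iW/4^L$ for an integer $1\le i\le4^L$. Given $w$, call its first $\tau$ units of weight \emph{early} and the rest \emph{late}:
\[
w^{\rm early}_t=\min\Bigl\{w_t,\ \max\Bigl\{0,\ \tau-\sum_{t'<t}w_{t'}\Bigr\}\Bigr\},\qquad w^{\rm late}=w-w^{\rm early}.
\]
Define the \emph{reference frequencies}
\[
p(j)=\frac1{|U|}+\frac1\tau\sum_tw^{\rm early}_t\one[j\in z_t],\qquad p(N)=\sum_{j\in N}p(j).
\]
They are already determined at every time $t$ with $w_t^{\rm late}>0$. Each pair $(W,\tau)$ gives two splitters.

\medskip\noindent\textbf{The sampling splitter.}
Its parts are indexed by $\{\mathrm{early},\mathrm{late}\}\times U$. For each $j\in z_t$, it sends weight $w_t^{\rm early}/\sigma$ to $(\mathrm{early},j)$ and weight $w_t^{\rm late}/\sigma$ to $(\mathrm{late},j)$. Its price is $2L$.

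\medskip\noindent\textbf{The screening splitter.}
It sends all early weight to one part, and accepts or rejects each time $t$ with $w^{\rm late}_t>0$. For $J\subseteq U$ with $|J|\le r$, define
\[
\quo(J)=W\prod_{j\in J}\bigl(128L\,p(j)\bigr),\qquad
\cnt_t(J)=\sum_{\substack{t'<t\text{ accepted}\\ J\subseteq z_{t'}}}w^{\rm late}_{t'} .
\]
We call $J$ \emph{light} at time $t$ if $\cnt_t(J)<\quo(J)$. For $|J|<r$ and $1\le i\le L$, let
\[
N^i_t(J)=\bigl\{j\notin J:\ \cnt_t(J+j)\ge128\,i\,p(j)\,\quo(J)\bigr\}.
\]
The elements of $N_t^L(J)$ are the \emph{neighbors} of $J$. For $j\notin J$, the set $J+j$ is light exactly when $j$ is not a neighbor of $J$.

The \emph{epoch} of time $t$ is $e_t=\sum_{J,i}|N^i_t(J)|$. The sets $N^i_t(J)$ only grow with $t$, so they are all constant within an epoch. The splitter handles time $t$ as follows.

\begin{center}
\fbox{\parbox{0.92\textwidth}{
\begin{enumerate}
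\item Search, in a fixed order, for a light set $J\subseteq z_t$ with $|J|<r$ and an index $i\in[L]$ such that
\[
|z_t\cap N^i_t(J)|>32\,p(N^i_t(J))+\Delta .
\]
\item If such a pair is found, reject $t$ and send $w^{\rm late}_t$ to the part $(\mathrm{reject},e_t,J,i)$.
\item Otherwise accept $t$ and send $w^{\rm late}_t$ to the part $(\mathrm{accept},e_t)$.
\end{enumerate}}}
\end{center}

Its price is $rL$.

There are at most $n4^L$ pairs $(W,\tau)$, so the sampling splitters have at most $6n^24^L\le e^{2L}$ parts in total. Since $e_t\le L|U|^{r+1}$, the screening splitters have at most $n4^L(3n)^{3r}\le e^{rL}$ parts in total. Thus these splitters form a menu, which we call the \emph{second menu}.

\subsection{The Early Part Predicts the Rest}

\begin{lemma}\label{lem:ref}
If $w$ is stable for the second menu, then there is a pair $(W,\tau)$ with $|w|<W\le2|w|$ such that:
\begin{itemize}
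\item[(a)] $|w^{\rm late}|_D\ge|w|_D/2$;
\item[(b)] $p(y)\le g^4L^4$;
\item[(c)] $\Pr_D[\bj\in N]\le16\,p(N)/\sigma+48L/B$ for every $N\subseteq U$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $W\in\Theta$ in the stated range. As $\tau$ increases from $0$ to $|w|$, the quantity $|w^{\rm early}|_D$ increases from $0$ to $|w|_D$ and is $1$-Lipschitz. It therefore lies in $[|w|_D/4,|w|_D/2]$ on an interval of length at least
\[
|w|_D/4\ge e^{-L}W/8\ge W/4^L .
\]
Choose an allowed $\tau$ in this interval. This gives (a).

Consider the sampling splitter for $(W,\tau)$, and let $\eta=2L/B$. Let $\mathbf h\in\{\mathrm{early},\mathrm{late}\}$ be the first coordinate of the random part, and let $E$ be the event $\mathbf h=\mathrm{early}$. The random part has the same law as $(\mathbf h,\bj)$. Stability therefore gives two facts. The law of $(\mathbf h,\bj)$ under $\Pr_D$ has divergence at most $\eta$ from its law under $\Pr$. Also, $I_D(\mathbf h;\bj)\le\eta$.

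Since $\Pr_D[E]\ge1/4$, Fact~\ref{fact:kl} gives $\Pr[E]\ge1/10$. By \eqref{eq:faithful} we have $\Pr_D[\bj\in y]=0$, so $\Pr[E,\ \bj\in y]\le2\eta$. Hence
\[
p(y)\le1+\sigma\Pr[\bj\in y\mid E]\le1+20\eta\sigma=1+40g^4L^3,
\]
which proves (b). For (c), apply Fact~\ref{fact:kl} first to the mutual information and then to the divergence:
\[
\tfrac14\Pr\nolimits_D[\bj\in N]\le2\Pr\nolimits_D[E,\ \bj\in N]+2\eta\le4\Pr[E,\ \bj\in N]+6\eta\le4p(N)/\sigma+6\eta .\qedhere
\]
\end{proof}

For the rest of this section, fix a stable $w$ and this pair $(W,\tau)$, and run the corresponding screening splitter.

\subsection{Many Satisfying Examples Are Accepted}

\begin{lemma}\label{lem:accept}
The accepting parts have total $D$-weight at least $|w|_D/4$.
\end{lemma}

\begin{proof}
Each rejecting part $\alpha=(\mathrm{reject},e,J,i)$ has a fixed set $N_\alpha$, namely the value of $N^i_t(J)$ during epoch $e$. Every time in this part satisfies $|z_t\cap N_\alpha|>32p(N_\alpha)+\Delta$.

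Consider the event that the random part is a rejecting part $\alpha$ and $\bj\in N_\alpha$. Under $\Pr_D$ it has probability at least
\[
\sum_\alpha\pi_\alpha\,\frac{32p(N_\alpha)+\Delta}{\sigma}.
\]
If the part and $\bj$ are instead drawn independently from their marginals, Lemma~\ref{lem:ref}(c) bounds its probability by
\[
\sum_\alpha\pi_\alpha\Bigl(\frac{16p(N_\alpha)}\sigma+\frac{48L}B\Bigr).
\]
Stability bounds the mutual information by $rL/B$. Applying Fact~\ref{fact:kl} and cancelling the terms involving $p(N_\alpha)$ gives
\[
\frac\Delta\sigma\sum_\alpha\pi_\alpha\le\frac{96L+2rL}{B}\le\frac{3rL}B .
\]
We have $\Delta/\sigma=L^{10}/g$ and $rL/B=L^9/g$, so $\sum_\alpha\pi_\alpha\le3/L\le1/4$. The claim now follows from Lemma~\ref{lem:ref}(a).
\end{proof}

\subsection{Light Sets Are Rare and Have Few Neighbors}

\begin{lemma}\label{lem:light}
The empty set is always light. Moreover:
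\begin{itemize}
\item[(a)] for $|J|\le r$, the accepted times at which $J$ is light and $J\subseteq z_t$ have total late weight at most $2\,\quo(J)$;
\item[(b)] if $t$ is accepted, and $J\subseteq z_t$ is light at time $t$ with $|J|<r$, then $|z_t\cap N_t^L(J)|\le3\Delta$.
\end{itemize}
\end{lemma}

\begin{proof}
The empty set is light because $|w|<W$. We have $W>e^{BL}\ge|U|^r$ and $p(j)\ge1/|U|$. Hence $\quo(J)\ge1$ for $|J|\le r$, and $p(j)\quo(J)\ge1$ for $|J|<r$. Each time adds at most $1$ to a count, so the weight in (a) is at most $\quo(J)+1\le2\,\quo(J)$.

For (b), write $Q=\quo(J)$ and $\beta_i=p(N^i_t(J))$. Call a time $t'$ \emph{relevant} if $t'<t$, it was accepted, and $J\subseteq z_{t'}$. The relevant times have total late weight less than $Q$, and $J$ was light at each of them.

Each $j\in N^1_t(J)$ appears in relevant times of weight at least $128p(j)Q$, and each $z_{t'}$ has $\sigma$ elements. So $\beta_1\le\sigma/128$.

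Now let $1\le i<L$ and $j\in N^{i+1}_t(J)$. When $j$ entered $N^i(J)$, its count exceeded the $i$th threshold by less than $1$. After that, it appeared in relevant times of weight at least $128p(j)Q-1\ge64p(j)Q$. Each relevant time passed the test for $(J,i)$, and $N^i_{t'}(J)\subseteq N^i_t(J)$. Summing over $j$,
\[
64Q\,\beta_{i+1}\le\sum_{t'\text{ relevant}}w^{\rm late}_{t'}\,|z_{t'}\cap N^i_{t'}(J)|\le Q\,(32\beta_i+\Delta).
\]
Thus $\beta_{i+1}\le\beta_i/2+\Delta/64$, and so $\beta_L\le2^{-L}\sigma+\Delta/32\le\Delta/16$. Finally, time $t$ passed the test for $(J,L)$, so $|z_t\cap N^L_t(J)|\le32\beta_L+\Delta\le3\Delta$.
\end{proof}

\section{Proof of the Approximation Theorem (Theorem~\ref{thm:approx})}

\subsection{One Polynomial per Epoch}

We regard a function of a set $z$ as a function of the indicators $\one[j\in z]$.

\begin{lemma}\label{lem:poly}
Let $w$ be stable for the second menu, and let $v^e$ be the part $(\mathrm{accept},e)$ of the screening splitter chosen in Lemma~\ref{lem:ref}. There are multilinear polynomials $Q_e$ in the indicators of elements of $y$, each of degree at most $d$ and with coefficients of total absolute value at most $e^{2dL}$, such that
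\[
\sum_e\sum_tv^e_t\,\bigl|\Av_y(z_t)-Q_e(z_t)\bigr|\le2e^{-L}|w| .
\]
\end{lemma}

\begin{proof}
Take two polynomials from Lemma~\ref{lem:cheb}:
\begin{align*}
P_1&\text{ with } R_1=g^4, & k_1&=L, & d_1&=g^2L^2;\\
P_2&\text{ with } R_2=g^4L^{15}, & k_2&=g^2L^{11}, & d_2&=g^3L^{14}.
\end{align*}
On the integers in $[0,2n]$ we have $|P_i|\le e^{d_iL}$. Let $Y\subseteq y$ contain each element independently with probability $\rho=d_1/R_1=L^2/g^2$.

\medskip\noindent\emph{Step 1: Subsampling.}
Fix $z$ and let $Z=|z\cap y|$. We claim that
\begin{equation}\label{eq:sub}
\mathbb E_Y\bigl|\Av_y(z)-P_1(Z)\Av_Y(z)\bigr|\le e^{-L}.
\end{equation}
The left side is $0$ if $Z=0$, and is $(1-\rho)^Z|P_1(Z)|$ otherwise. The bound is immediate for $1\le Z\le R_1$. For $\xi=Z/R_1>1$ it follows from $(1-\rho)^Z(2\xi)^{d_1}\le(2\xi e^{-\xi})^{d_1}\le1$.

\medskip\noindent\emph{Step 2: Expanding over non-neighbors.}
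Fix an epoch $e$ and write $N(J)$ for the neighbor set of $J$ in that epoch. We build a tree whose vertices are pairs $(J,S)$ of disjoint subsets of $Y$, starting from $(\emptyset,Y)$. If $|J|<r$, the vertex $(J,S)$ has one child $(J+j,S_j)$ for each $j\in S\setminus N(J)$, where
\[
S_j=(S\cap N(J))\cup\{i\in S\setminus N(J):i<j\}.
\]
Every set $J$ in the tree is light.

Distinct vertices have distinct sets $J$. To see this, consider sibling vertices obtained by adding $j$ and $j'$, with $j<j'$. All sets in the subtree of the second contain $j'$. No set in the subtree of the first does, because $j'\notin S_j$.

Conditioning on the smallest element of $z\cap(S\setminus N(J))$ gives the identity
\[
\Av_S(z)=\Av_{S\cap N(J)}(z)-\sum_{j\in S\setminus N(J)}\one[j\in z]\,\Av_{S_j}(z).
\]
Applying it throughout the tree, we obtain
\begin{equation}\label{eq:tree}
\Av_Y(z)=\sum_{(J,S):\,|J|<r}(-1)^{|J|}\one[J\subseteq z]\,\Av_{S\cap N(J)}(z)
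+(-1)^r\sum_{(J,S):\,|J|=r}\one[J\subseteq z]\,\Av_S(z).
\end{equation}
Define
\[
G_e(z)=\sum_{(J,S):\,|J|<r}(-1)^{|J|}\one[J\subseteq z]\,P_2\bigl(|z\cap S\cap N(J)|\bigr),
\qquad Q_e(z)=P_1(|z\cap y|)\,G_e(z).
\]

\medskip\noindent\emph{Step 3: The error of $G_e$.}
At an accepted time $t$, the last sum in \eqref{eq:tree} is at most the number of light $r$-element subsets of $z_t\cap Y$. By Lemma~\ref{lem:light}(a), its expectation over $Y$, summed over all accepted times with their weights, is at most
\[
\rho^r\sum_{J\subseteq y,\ |J|=r}2\,\quo(J)\le2W\,\frac{(128L\rho\,p(y))^r}{r!}\le2W\Bigl(\frac{128e}{L}\Bigr)^r\le2We^{-r}.
\]
Here we used $r!\ge(r/e)^r$ and $L\rho\,p(y)\le g^2L^7=r/L$, which follows from Lemma~\ref{lem:ref}(b).

Next, fix an accepted time $t$ and a light set $J\subseteq z_t$ with $|J|<r$. By Lemma~\ref{lem:light}(b), the variable $X=|z_t\cap Y\cap N(J)|$ is binomial with mean at most $3\Delta\rho=3R_2/L$. Hence $\Pr[X>R_2]\le(3e/L)^{R_2}\le e^{-R_2}$.

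If $J$ occurs in the tree, the argument of $P_2$ in its term is at most $X$. The expected error of this term is therefore at most
\[
e^{-k_2}+e^{-R_2}e^{d_2L}\le2e^{-k_2}.
\]
There are at most $|U|^r\le e^{rL}$ such sets $J$. Combining the two bounds,
\begin{equation}\label{eq:G}
\mathbb E_Y\sum_e\sum_tv^e_t\,|\Av_Y(z_t)-G_e(z_t)|\le\bigl(4e^{-r}+2e^{rL-k_2}\bigr)|w|\le e^{-d_1L-L}|w| .
\end{equation}
Since $|P_1|\le e^{d_1L}$, inequalities \eqref{eq:sub} and \eqref{eq:G} give the stated error bound in expectation. We fix a set $Y$ that attains it.

\medskip\noindent\emph{Step 4: Degree and coefficients.}
The degree of $Q_e$ is at most $d_1+r+d_2\le d$. On all subsets of $y$ we have $|Q_e|\le e^{(d_1+r+d_2)L}\le e^{dL}$. By M\"obius inversion, each coefficient of its multilinear form has absolute value at most $2^de^{dL}$. There are at most $(2n+1)^d$ coefficients, so their absolute values sum to at most $e^{2dL}$.
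\end{proof}

\subsection{Putting the Pieces Together}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
A feature in $\Phi$ is specified by four choices:
\begin{enumerate}
\item a node $w$ of cost at most $BL^3$ for the first menu, with the all-ones root;
\item a threshold $\theta\in\Theta$;
\item a node $v$ of cost at most $BL^3$ for the second menu, in the sparse instance given by $(w,\theta)$;
\item a conjunction $C$ of at most $d$ literals.
\end{enumerate}
Its value at time $t$ is $v_t\,C(a_t)$. Nodes are specified by their paths from the root, so these rules are causal and do not depend on $T$.

By \eqref{eq:count}, $|\Phi|\le9ne^{4BL^3}(2n+1)^d\le2^{dL}$. Set $A=2^{4dL}$. Then $A^2|\Phi|/\eps^2\le2^{10dL}=M$, which gives (i).

Each splitter maintains at most $M$ counters. All weights are integer multiples of $4^{-L}\sigma^{-BL^3}$, so exact rational arithmetic suffices. This gives (ii).

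For (iii), apply Lemma~\ref{lem:decomp} to the first menu. At each stable node we mark the part $\{|x_t^{w,\theta}|\le\sigma\}$ supplied by Lemma~\ref{lem:trim}. This produces at most $3e^{2BL^3}$ sparse instances. They satisfy \eqref{eq:faithful}, and their roots sum to at most the all-ones weighting.

Now apply Lemma~\ref{lem:decomp} to the second menu in each of these instances. Lemma~\ref{lem:accept} allows us to mark the accepting parts. Let $\mathcal V$ be the collection of all marked parts obtained in this second stage. Then $\sum_{v\in\mathcal V}v_t\le1$ for all $t$, and
\[
\sum_{t\in D}\Bigl(1-\sum_{v\in\mathcal V}v_t\Bigr)\le4e^{-L}M+e^{3BL^3}+3e^{5BL^3}\le5e^{-L}M .
\]

For $v\in\mathcal V$, let $Q_v$ be its polynomial from Lemma~\ref{lem:poly}. It involves only elements of $y$, so by \eqref{eq:faithful} it may be evaluated on $x_t$ in place of $z_t$. Put
\[
F_t=\sum_{v\in\mathcal V}v_t\,Q_v(x_t).
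\]
A monomial of degree at most $d$ in the indicators $\one[j\in x_t]$ is a conjunction of at most $d$ literals of $a_t$. Hence $F$ is a linear combination of features in $\Phi$, with coefficients of total absolute value at most $9e^{4BL^3}e^{2dL}\le A$.

By Lemma~\ref{lem:decomp}(c), the stable nodes used in the second stage have total weight at most $8LM$. Lemma~\ref{lem:poly} therefore gives
\[
\sum_t|T(a_t)-F_t|\le5e^{-L}M+2e^{-L}\cdot8LM\le\eps M .\qedhere
\]
\end{proof}

\part{Applications to Online Learning}

\section{Learning DNF Formulas}

We run the perceptron algorithm on the causal features, computing them from the sequence of past \emph{mistakes}. Use labels $\pm1$, and take $M,A,\Phi$ from Theorem~\ref{thm:approx} with $\eps=1/(8s)$.

\begin{center}
\fbox{\parbox{0.92\textwidth}{
Start with $u=0\in\mathbb R^\Phi$ and an empty list. In each trial, given an example $a$:
\begin{enumerate}
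\item Let $a_1,\dots,a_{t-1}$ be the current list. Compute the feature vector $\Phi_t=(\phi_t)_{\phi\in\Phi}$ for the sequence $a_1,\dots,a_{t-1},a$.
\item Predict $+1$ if $\langle u,\Phi_t\rangle>0$, and $-1$ otherwise.
\item If the prediction is wrong, append $a_t=a$ to the list and add $\ell_t\Phi_t$ to $u$, where $\ell_t$ is the true label.
\end{enumerate}}}
\end{center}

\begin{proof}[Proof of Theorem~\ref{thm:dnf}]
Each trial takes time $\mathrm{poly}(M)$. Suppose the algorithm makes $M$ mistakes. At each mistake $\ell_t\langle u,\Phi_t\rangle\le0$, so $\|u\|_2^2$ increases by at most $|\Phi|$. After the $M$th mistake, every feature therefore satisfies
\[
\Bigl|\sum_t\ell_t\phi_t\Bigr|\le\sqrt{M|\Phi|}.
\]
Apply Theorem~\ref{thm:approx} to the list of mistakes. For every conjunction $T$, including the empty one,
\[
\Bigl|\sum_t\ell_tT(a_t)\Bigr|\le\eps M+A\sqrt{M|\Phi|}\le2\eps M .
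\]
If the target is $T_1\vee\dots\vee T_s$, then $\ell_t\bigl(2\sum_iT_i(a_t)-1\bigr)\ge1$ for every $t$. Summing over $t$ gives
\[
M\le(2s+1)\cdot2\eps M\le\tfrac34M,
\]
a contradiction. So the algorithm makes fewer than $M$ mistakes.
\end{proof}

\begin{remark}
The proof uses only that the target is the sign of a nowhere-zero integer combination of conjunctions of total weight at most $2s+1$. The same algorithm therefore learns every such function, including $s$-clause CNFs.
\end{remark}

\section{Agnostic Learning of Conjunctions}

\begin{proof}[Proof of Theorem~\ref{thm:agn}]
Take $M,A,\Phi$ from Theorem~\ref{thm:approx} with accuracy $\eps'=1/\lceil2/\eps\rceil$. Divide the trials into blocks of length $M$, and restart the features at the beginning of each block.

Within a block, run online gradient descent \cite{Zin03} on the losses $\lambda_t(u)=|\langle u,\Phi_t\rangle-b_t|$. Start from $u_1=0$ and set $u_{t+1}=u_t-\eta\gamma_t$, where $\eta=\eps'/|\Phi|$ and $\gamma_t=\pm\Phi_t$ is a subgradient of $\lambda_t$ at $u_t$. The output $q_t$ is $\langle u_t,\Phi_t\rangle$ clipped to $[0,1]$, so $|q_t-b_t|\le\lambda_t(u_t)$.

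Let $c$ be the vector that approximates $T$ on a complete block. By convexity,
\[
\lambda_t(u_t)-\lambda_t(c)\le\langle\gamma_t,u_t-c\rangle\le\frac{\|u_t-c\|_2^2-\|u_{t+1}-c\|_2^2}{2\eta}+\frac{\eta|\Phi|}2 .
\]
Summing over the block bounds the total by $A^2|\Phi|/(2\eps')+\eps'M/2\le\eps'M$. Also,
\[
\sum_t\lambda_t(c)\le\sum_t|T(a_t)-b_t|+\eps'M .
\]
The regret on each complete block is thus at most $2\eps'M\le\eps M$. An incomplete final block contributes at most $M$.
\end{proof}

\end{document}
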